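# The Bender–Wu singularities are square-root branch points

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1969 Bender and Wu found, by heuristic and numerical arguments, that the energy levels of the quartic anharmonic oscillator cross in pairs at square-root branch points. We prove this for all levels and all complex couplings. We prove the same statement for the PT-symmetric cubic oscillator and for Mathieu's equation. For Mathieu's equation we also determine the limiting density of the branch points and the exact asymptotic constant for the radii of convergence of the eigenvalue series.

## 1. Introduction

Consider three eigenvalue problems with a complex parameter $p$, where $p=a$ or $p=q$:

$$-y''+(x^4+ax^2)y=Ey,\qquad y\in L^2(\mathbb R);\tag{Q}$$

$$-y''+i(x^3-ax)y=Ey,\qquad y\in L^2(\mathbb R);\tag{C}$$

$$-y''+2q\cos(2x)\,y=Ey,\qquad 0\le x\le \pi/2.\tag{M}$$

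In (M) we impose a Dirichlet or Neumann condition at each end. The four choices give the four classes of Mathieu characteristic values.

### Previous results

**Quartic oscillator.** Problem (Q) is the oscillator $-d^2/dx^2+x^2+gx^4$ of Bender and Wu [BW], rescaled with $a=g^{-2/3}$. The first rigorous results on its singularities are due to Simon [Sim] and to Loeffel and Martin [LM]. The latter showed that there are none in $|\arg a|<2\pi/3$.

Eremenko and Gabrielov [EG1] proved that the levels of each parity form one multivalued function, and that its singularities are algebraic branch points, finitely many over each bounded set. Their theorem leaves the *order* of the branch points undetermined. The square-root picture is supported by numerics [Sha] and by WKB analysis [DP]. It is not automatic, since other Hamiltonians have branch points of higher order [BH].

**Cubic oscillator.** The branch points of (C) were studied numerically and semiclassically in [Al, DT]. Rigorous results cover a sector free of crossings [GM] and real values of $a$ [EG2, GG].

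**Mathieu's equation.** The singularities are algebraic branch points [MS]. Blanch and Clemm [BC] computed double points up to order 15, and Hunter and Guerrieri [HG] derived formal asymptotics.

Let $\rho_m$ be the radius of convergence at $q=0$ of an eigenvalue $\lambda_m(q)$ with $\lambda_m(0)=m^2$. Meixner and Schäfke [MS] proved $\rho_m\le Cm^2$ and conjectured quadratic growth. Volkmer proved this, and then obtained the bound ([V]; see [DLMF, §28.6], where the index is about $m/2$)

$$\liminf_{m\to\infty}\frac{\rho_m}{m^2}\ge R_*:=\frac14k_*\sqrt{1-k_*^2}\;\mathbf K(k_*)^2=0.51045\ldots\tag{1}$$

Here $\mathbf K,\mathbf E$ are the complete elliptic integrals, and $k_*=0.9089\ldots$ is the root of $\mathbf K=2\mathbf E$.

To my knowledge, triple eigenvalues had not been excluded for all complex parameters in any of the three problems, and (1) had not been proved sharp.

### New results

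**Theorem 1.** *In each of (Q), (C) and (M), for every $p\in\mathbb C$, every eigenvalue has algebraic multiplicity at most two. If $E_0$ is a double eigenvalue at $p_0$, the eigenvalues near $E_0$ are*
$$E=E_0\pm c\,(p-p_0)^{1/2}+O(p-p_0),\qquad c\ne0 .$$

With [EG1], this shows that every singularity of a level of the quartic oscillator at $g\neq0,\infty$ is a square-root branch point at which exactly two levels meet.

For the next theorem let $\operatorname{Im}q>0$. With principal square roots, put
$$f_\pm(t)=E\pm2q\cosh2t,\qquad h_\pm=\sqrt{\pm q},\qquad S_\pm(E,q)=\int_{\mathbb R}\Big(\sqrt{f_\pm}-2h_\pm\cosh t\Big)dt .$$
Let $\Pi_q=2q[-1,1]+[0,\infty)$. A *double point* is a pair $(E,q)$ such that $E$ is a double eigenvalue of one of the four problems (M).

**Theorem 2.** *For each $q$ with $\operatorname{Im}q>0$, exactly one $E_*(q)\in\Pi_q$ satisfies the Boutroux conditions*
$$\operatorname{Re}S_+=\operatorname{Re}S_-=0 .$$
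*Put $I_\pm(q)=\pi^{-1}\operatorname{Im}S_\pm(E_*(q),q)$. The Jacobian $|\nabla I_+\times\nabla I_-|$ is positive and homogeneous of degree $-1$. If $A$ is a compact subset of the upper half-plane whose boundary has area zero, then*
$$\lim_{N\to\infty}N^{-2}\,\#\{\text{double points with }q\in N^2A\}=\int_A|\nabla I_+\times\nabla I_-|\,d^2q .$$

**Theorem 3.** $\displaystyle\lim_{m\to\infty}\rho_m/m^2=R_*$.

### Method

The idea comes from Bothner and Miller [BM]. Starting from Stokes data, they locate the poles of rational Painlevé-III functions by quantizing two periods of an elliptic curve that satisfies Boutroux conditions. The resulting lattice is nondegenerate because the derivatives of the two periods, with respect to the free coefficient of the curve, have non-real ratio [BM, §§2.2, 4.7].

We apply this two-period mechanism to level crossings, and make it exact so that no large parameter is needed. The periods are replaced by the logarithms of two Stokes data $X,Y$, and the eigenvalue condition becomes a linear relation between $1$, $X$ and $Y$. The nondegeneracy of the periods is replaced by the fact that the zeros of $X$ and $Y$ lie on opposite sides of a strip.

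Theorems 2 and 3 come from the semiclassical limit of this relation. The limiting curve is the curve of [BM, §4.1.1], and Theorem 2 is the counterpart of [BM, Theorem 3].

Functional relations between Stokes data go back to Sibuya [Sib] and Voros [Vo]; see [FG] for Mathieu's equation. They were combined with half-plane bounds on zeros in the reality proofs [DDT, Shin].

## 2. Preliminaries

Write $W[u,v]=uv'-u'v$. The characteristic function $D(E,p)$ is the Wronskian of two nontrivial solutions, entire in $(E,p)$, that satisfy the left and right boundary conditions respectively. The algebraic multiplicity of an eigenvalue is its order as a zero of $D(\cdot,p)$.

We use four standard facts. The asymptotics hold uniformly in closed subsectors and may be differentiated.

**(F1)** [Sib, Theorem 6.1]. The equation $y''=(x^4+ax^2-E)y$ has a solution $y(x;a,E)$, entire in all variables, with
$$y=x^{-1}e^{-\Phi}\big(1+O(|x|^{-1/2})\big),\qquad \Phi=\tfrac13x^3+\tfrac12ax,\qquad|\arg x|<\pi/2 .$$
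Likewise $y''=(x^3+ax+E)y$ has an entire solution asymptotic to $x^{-3/4}\exp(-\frac25x^{5/2}-ax^{1/2})$ in $|\arg x|<3\pi/5$.

**(F2)** [Ol, Ch. 7]. For $h\ne0$, the equation $\psi''=(E+2h^2\cosh2t)\psi$ has a solution, entire in $(t,E)$, with $\psi\sim(he^t)^{-1/2}\exp(-he^t)$ as $\operatorname{Re}t\to+\infty$ in $|\arg h+\operatorname{Im}t|<3\pi/2$.

**(F3)** [Ol, Ch. 6, Theorem 11.1]. Let $f$ be analytic on $[t_0,\infty)$ with no values in $(-\infty,0]$. Suppose that $\mathcal V(t)=\int_t^\infty|f^{-1/4}(f^{-1/4})''|$ is finite. Then $y''=fy$ has a solution
$$f^{-1/4}e^{-\int_{t_0}^t\sqrt f}\,(1+\epsilon),\qquad |\epsilon|,\ |f^{-1/2}\epsilon'|\le e^{\mathcal V(t)}-1 .$$

**(F4)** The values and first derivatives at $0$ of the solutions in (F1), and in (F2) when $\operatorname{Re}h>0$, are entire functions of $E$ of order less than $1$.

To see (F4) for a potential of degree $d$, apply (F3) on $x\ge C(1+|E|)^{1/d}$ and Gronwall's inequality on the remaining interval. This gives order at most $\frac12+\frac1d$. For (F2), splitting at $e^t=C(1+|E|)^{1/2}$ gives order at most $\frac12$.

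**Lemma 1.** *Let $G,X,Y$ be entire functions of order less than $1$.*

1. *If $G$ is nonconstant and its zeros lie in an open or closed half-plane, so do the zeros of $G'$.*
2. *Suppose the zeros of $X$ lie in $\operatorname{Im}E\le\alpha$ and those of $Y$ in $\operatorname{Im}E\ge\beta$. If $c$ is a constant and $F=c+X+Y\not\equiv0$, then $F$ has no zero of order at least $3$ in $\alpha<\operatorname{Im}E<\beta$.*

*Proof.* Hadamard's theorem gives $G'/G=\sum_j(E-z_j)^{-1}$, summed over the zeros of $G$. The sum is nonempty when $G$ is nonconstant. Its imaginary part is negative if $E$ lies above all the zeros, and positive if $E$ lies below them. After a rotation this proves part 1.

For part 2, suppose $F=F'=F''=0$ at a point $E_0$ of the strip. Since $F\not\equiv0$, at least one of $X,Y$ is nonconstant. By part 1 its derivative is nonzero at $E_0$. Hence $X'(E_0)=-Y'(E_0)\ne0$, and
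$$X''/X'=Y''/Y'\quad\text{at }E_0 .$$
By part 1, the zeros of $X'$ lie below $E_0$ and those of $Y'$ lie above it. Therefore
$$\operatorname{Im}(X''/X')\le0\le\operatorname{Im}(Y''/Y')\quad\text{at }E_0 .$$
Equality forces $X'$ and $Y'$ to be constant. Then $F'\equiv0$ and $F\equiv0$, a contradiction. ∎

**Lemma 2.** *In each of the three problems, $\partial_pD\ne0$ at a multiple eigenvalue.*

*Proof.* Write the equation as $y''=fy$, let $y$ be the eigenfunction, and put $u=y^2$. Differentiating the Wronskian gives
$$(\partial_ED,\partial_pD)=\kappa\Big(\int u,\ -\int u\,\partial_pf\Big),\qquad\kappa\ne0 .$$
Suppose both integrals vanish. Since $u'''=4fu'+2f'u$, integration by parts gives
$$\int(g'''-4fg'-2f'g)\,u=0\tag{2}$$
whenever there are no boundary terms.

In (Q) and (C), $f$ has degree $d=4$ or $3$. The moments of $u$ of orders $0,\dots,d-2$ vanish; in (Q) we use here that $u$ is even. For $g=x^n$, the bracket in (2) has degree exactly $n+d-1$. So all moments vanish. Since $u$ decays faster than exponentially, its Fourier transform is entire, and $u\equiv0$. This is a contradiction.

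In (M), $q\neq0$ because the spectrum at $q=0$ is simple. The function $u$ extends to an even $\pi$-periodic function orthogonal to $1$ and $\cos 2x$. For $g=\sin2nx$, the bracket in (2) is a cosine polynomial with top term $-(8n+4)q\cos2(n+1)x$. By induction all Fourier coefficients of $u$ vanish, again a contradiction. ∎

By Lemma 2 and the implicit function theorem, Theorem 1 follows once we exclude zeros of $D(\cdot,p)$ of order at least $3$.

Each problem is symmetric under $(E,p)\mapsto(\bar E,\bar p)$. For real $p$, problems (Q) and (M) are self-adjoint with simple spectrum. In these two problems we may therefore assume $\operatorname{Im}p>0$.

## 3. The quartic oscillator

### The three-term relation

Let $\zeta=e^{i\pi/3}$. For $k\in\mathbb Z/6\mathbb Z$ define
$$y_k(x;a,E)=\zeta^{-k}\,y(\zeta^{-k}x;\zeta^{-2k}a,\zeta^{2k}E).$$
These functions all solve the equation in (Q), and
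$$y_k\sim x^{-1}e^{-(-1)^k\Phi}\qquad\text{in }|\arg x-k\pi/3|<\pi/2 .$$
Write $W_{jk}=W[y_j,y_k]$. Then $W_{k,k+1}=2(-1)^k$ and $y_{k+3}(x)=-y_k(-x)$. Up to a constant, $D=y_0(0)y_0'(0)$, and the two factors have no common zero.

Put
$$X=\tfrac12W_{14}=y_1(0)y_1'(0),\qquad Y=\tfrac12W_{15},\qquad Z=\tfrac12W_{04}.$$
These have order less than $1$ in $E$ by (F4). Evaluating $W_{01}=2$ and $W_{04}=2Z$ at $x=0$ gives
$$Z-1=y_0'(0)\,y_1(0),\qquad Z+1=y_0(0)\,y_1'(0).\tag{3}$$
The Plücker identity $W_{01}W_{45}-W_{04}W_{15}+W_{05}W_{14}=0$ gives $YZ=1+X$. Hence
$$1+X-\varepsilon Y=Y\,(Z-\varepsilon),\qquad\varepsilon=\pm1.\tag{4}$$

### Location of the zeros

Below, $c_1,c_2,c_3$ denote positive numbers that may change from line to line.

If $D=0$, multiply the equation by $\bar y_0$ and integrate over $[0,\infty)$. This gives the first implication below. The second is the same statement at the parameters $(\zeta^{-2}a,\zeta^2E)$:
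$$D=0\ \Rightarrow\ E=c_1+c_2a,\qquad\qquad X=0\ \Rightarrow\ E=c_1\zeta^{-2}+c_2\zeta^2a.\tag{5}$$
The same integral identity bounds $\operatorname{Re}E$ below at the zeros of $D$, for every complex $a$. So none of the factors in (3) vanishes identically in $E$.

**Lemma 3.** *Let $\operatorname{Im}a>0$ and $\lambda=E+a^2/4$. If $Y=0$, then $\operatorname{Im}\lambda>0$. If $Z=0$, then $\operatorname{Im}\lambda<0$.*

The computation behind this lemma is a position-space form of the Buslaev–Grecchi equivalence [BG].

*Proof.* First let $a\in\mathbb C$ be arbitrary and suppose $Y=0$. Then $y_1$ and $y_{-1}$ are proportional. They have the same asymptotics in overlapping sectors, so they are equal. Thus $w=e^{-\Phi}y_1$ satisfies $xw=1+O(|x|^{-1/2})$ in closed subsectors of $|\arg x|<5\pi/6$. It also satisfies
$$w''+2x(xw)'+aw'+\lambda w=0 .$$
Fix $|\eta|<\pi/3$ and put $v(z)=w(e^{i\eta}z)$. Then
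$$e^{-2i\eta}v''+2e^{i\eta}z(zv)'+ae^{-i\eta}v'+\lambda v=0.\tag{6}$$

Let $g=v$ or $g=zv$. In $\operatorname{Re}z\ge0$, $g$ is bounded and nonconstant, and Cauchy's estimates give $g'=O(|z|^{-3/2})$. Apply $\oint\bar gg'\,dz=2i\iint|g'|^2$ to large right half-discs. In the limit,
$$J(g):=\int_{\mathbb R}\overline{g(is)}\,g'(is)\,ds=-2\iint_{\operatorname{Re}z>0}|g'|^2<0 .$$

Now multiply (6) by $\bar v$ and integrate over $z=is$, $s\in\mathbb R$. On this line,
$$\int\bar vv''\,ds=\int|v'|^2ds,\qquad\int\bar v\,z(zv)'\,ds=-J(zv),\qquad\int\bar vv'\,ds=J(v).$$
Dividing by $\int|v|^2ds$, we obtain
$$Y=0\ \Rightarrow\ \lambda=-c_1e^{-2i\eta}-c_2e^{i\eta}+c_3\,ae^{-i\eta}.\tag{7}$$
Taking $\eta=0$ proves the first assertion.

For the second, note that $y_{k+1}(\zeta x;\zeta^2a,\zeta^{-2}E)=\zeta^{-1}y_k(x;a,E)$. So $Z(a,E)=0$ if and only if $Y(\zeta^2a,\zeta^{-2}E)=0$. This substitution replaces $\lambda$ by $\zeta^{-2}\lambda$.

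Let $\varphi=\arg a\in(0,\pi)$ and apply (7) with $\eta=\varphi/3$. The result is
$$\lambda=c_1e^{-i(\pi+2\varphi)/3}+c_2e^{-i(\pi-\varphi)/3}+c_3|a|\,e^{-2i(\pi-\varphi)/3}.$$
All three terms lie in the open lower half-plane. ∎

### Proof of Theorem 1 for (Q)

Let $\operatorname{Im}a>0$ and let $E_0$ be an eigenvalue of multiplicity $r\ge2$. By (3), for some $\varepsilon=\pm1$, the function $Z-\varepsilon\not\equiv0$ vanishes at $E_0$ to order at least $r$. In particular $Z$ is nonconstant and $\partial_EZ(E_0)=0$.

Lemmas 1(1) and 3 give $\operatorname{Im}(E_0+a^2/4)<0$. Together with (5), this yields
$$0<\operatorname{Im}E_0<\beta:=-\tfrac14\operatorname{Im}a^2 .$$
So $\operatorname{Im}a^2<0$, which means $\pi/2<\arg a<\pi$. Then $\zeta^{-2}$ and $\zeta^2a$ both lie in the lower half-plane. By (5), so do the zeros of $X$. By Lemma 3, the zeros of $Y$ lie in $\operatorname{Im}E>\beta$.

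By (4), the function $1+X-\varepsilon Y\not\equiv0$ vanishes at $E_0$ to order at least $r$. Lemma 1(2) gives $r=2$. ∎

## 4. The cubic oscillator

Problem (C) is the equation $y''=(x^3+ax+E)y$ restricted to the imaginary axis. Let $\omega=e^{2\pi i/5}$. For $k\in\mathbb Z/5\mathbb Z$, let $y_k$ be a constant multiple of $y(\omega^{-k}x;\omega^{-2k}a,\omega^{-3k}E)$. It decays in $|\arg x-2\pi k/5|<\pi/5$.

By (F1), the Wronskians $W[y_k,y_{k+1}]$ are nonzero and independent of $(a,E)$. Since $5$ is odd, we can choose the multiples so that they all equal $-1$.

Put $\sigma_k=W[y_{k-1},y_{k+1}]$, so that $D=\sigma_0$. The Plücker identity reads $\sigma_k\sigma_{k+1}=1+\sigma_{k+3}$. Therefore
$$\sigma_0\sigma_4=1+\sigma_2,\qquad\sigma_0\sigma_1=1+\sigma_3,\qquad\sigma_0\sigma_1\sigma_4=1+\sigma_1+\sigma_4.\tag{8}$$

**Lemma 4.** *Let $a=-3b^2$, $|\theta-72^\circ k|<18^\circ$ and $\operatorname{Re}(be^{-i\theta})\ge0$. Every zero $E$ of $\sigma_k$ satisfies*
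$$\operatorname{Re}\big(e^{-3i\theta}(E-2b^3)\big)>0 .$$

*Proof.* If $\sigma_k=0$, then $u(s)=y_{k+1}(b+ie^{i\theta}s)$ decays as $s\to\pm\infty$. Multiplying its equation by $\bar u$ and integrating gives
$$e^{-3i\theta}(E-2b^3)\int|u|^2=e^{-5i\theta}\int|u'|^2+i\int s^3|u|^2+3be^{-i\theta}\int s^2|u|^2 .$$
Take real parts and use $\cos5\theta>0$. ∎

We refer to this inequality by the triple $(k,b,\theta)$. When $\theta$ is an endpoint of its range, we mean the non-strict inequality obtained in the limit. The lemma also shows that no $\sigma_k$ vanishes identically in $E$.

### Proof of Theorem 1 for (C)

By conjugation we may assume $a=-3c^2$, where $c=0$ or $\gamma=\arg c\in[0^\circ,90^\circ]$.

Let $E_0$ be a multiple zero of $\sigma_0$. By (8), $\sigma_2$ and $\sigma_3$ are nonconstant and their $E$-derivatives vanish at $E_0$. By Lemma 1(1), $E_0$ satisfies the inequalities of Lemma 4 for $k=0,2,3$.

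*Case 1: $c\neq0$ and $\gamma<48^\circ$.* Put $\theta=18^\circ$. The triples $(0,c,18^\circ)$ and $(3,-c,198^\circ)$ give
$$\operatorname{Re}\big(e^{-3i\theta}(E_0+2c^3)\big)\le0\le\operatorname{Re}\big(e^{-3i\theta}(E_0-2c^3)\big).\tag{9}$$
Hence $\cos(3\gamma-54^\circ)\le0$, which is false.

*Case 2: $c\ne0$ and $48^\circ\le\gamma<60^\circ$.* Put $\theta=\gamma+90^\circ$. The triples $(2,c,\theta)$ and $(3,-c,\theta+60^\circ)$ give (9) with the second inequality strict. This is impossible because $\operatorname{Re}(e^{-3i\theta}c^3)=0$.

*Case 3: $c=0$ or $\gamma\ge60^\circ$.* Put $\beta=-2\operatorname{Im}c^3$. The triples $(2,c,150^\circ)$ and $(3,-c,210^\circ)$ give $-\beta<\operatorname{Im}E_0<\beta$.

The triple $(1,c,90^\circ)$ places the zeros of $\sigma_1$ in $\operatorname{Im}E\le-\beta$. The triple $(4,-c,270^\circ)$ places the zeros of $\sigma_4$ in $\operatorname{Im}E\ge\beta$. By Lemma 1(2) and the last identity in (8), $E_0$ has multiplicity two. ∎

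## 5. Mathieu's equation

Let $\operatorname{Im}q>0$. Multiplying (M) by $\bar y$ and integrating shows that every eigenvalue satisfies
$$E\in\Pi_q,\qquad|\operatorname{Im}E|<2\operatorname{Im}q.\tag{10}$$

The substitution $x=\pi/2-it$ turns (M) into $y''=f_+y$, with boundary conditions at $t=0$ and $t=-i\pi/2$. Let $\psi_\pm$ be the solutions in (F2) with $h=h_\pm$. Since $h_-=-ih_+$, the asymptotics give $\psi_-(t)=\psi_+(t-i\pi/2)$. Define
$$Q_\pm(E,q)=-\psi_\pm(0)\,\psi_\pm'(0).$$
If $Q_\pm=0$, then $\int_0^\infty(|\psi_\pm'|^2+f_\pm|\psi_\pm|^2)\,dt=0$. Taking imaginary parts gives
$$Q_+=0\ \Rightarrow\ \operatorname{Im}E<-2\operatorname{Im}q,\qquad\quad Q_-=0\ \Rightarrow\ \operatorname{Im}E>2\operatorname{Im}q.\tag{11}$$

Put $\psi=\psi_+$, $\chi_0(t)=\psi(-t)$ and $\chi_1(t)=\psi(-i\pi-t)$. Evaluating at $t=0$ and at $t=-i\pi/2$ gives $W[\psi,\chi_0]=2Q_+$ and $W[\psi,\chi_1]=2Q_-$.

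By (F2), $\psi(t-i\pi)\sim i(h_+e^t)^{-1/2}\exp(h_+e^t)$ as $t\to+\infty$. Hence
$$W[\chi_0,\chi_1]=-W[\psi,\psi(\cdot-i\pi)]=-2i .$$
For $\varepsilon_0,\varepsilon_1=\pm1$ we obtain
$$F:=\tfrac12W[\psi+\varepsilon_0\chi_0,\ \psi+\varepsilon_1\chi_1]=\varepsilon_1Q_--\varepsilon_0Q_+-i\varepsilon_0\varepsilon_1.\tag{12}$$

### Proof of Theorem 1 for (M)

The solution $\psi+\varepsilon_j\chi_j$ satisfies the Neumann condition ($\varepsilon_j=1$) or the Dirichlet condition ($\varepsilon_j=-1$) at the corresponding endpoint. Both solutions are nontrivial when $Q_+Q_-\ne0$.

By (11), in the strip $|\operatorname{Im}E|<2\operatorname{Im}q$ the function $F$ therefore equals $D$ times a zero-free holomorphic function. By (10) this strip contains the whole spectrum. Now (11), (12) and Lemma 1(2) exclude zeros of order at least $3$. ∎

This completes the proof of Theorem 1.

## 6. The lattice of double points

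In this section, primes on $Q_\pm$ and $S_\pm$ denote $\partial_E$.

### The two periods

Let $U_\pm$ be the open set of $(E,q)$ with $\operatorname{Im}q>0$ for which $f_\pm(\mathbb R)$ misses $(-\infty,0]$. It contains all points with $|\operatorname{Im}E|<2\operatorname{Im}q$, and all points with $E\in\Pi_q\setminus\{\mp2q\}$.

The function $S_\pm$ is holomorphic on $U_\pm$ and homogeneous of degree $\frac12$. By dominated convergence it extends continuously to $E=\mp2q$ from the region $|\operatorname{Im}E|\le2\operatorname{Im}q$. Direct integration gives
$$S_\pm(\mp2q,q)=-4h_\pm,\qquad\operatorname{Re}h_\pm>0.\tag{13}$$

Apply (F3) to $N^2f_\pm$ on $[0,\infty)$, and match the normalization (F2) using $\int_0^t\sqrt{f_\pm}=h_\pm e^t+\frac12S_\pm+o(1)$. Since $f_\pm'(0)=0$, we get
$$Q_\pm(N^2E,N^2q)=e^{NS_\pm(E,q)}\big(1+O(\mathcal V_\pm/N)\big)\qquad\text{when }\mathcal V_\pm\le N.\tag{14}$$
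Here $\mathcal V_\pm=\int_0^\infty|f_\pm^{-1/4}(f_\pm^{-1/4})''|\,dt$ is locally bounded on $U_\pm$.

Let $\theta=\arg q$ and $E\in\Pi_q\setminus\{\pm2q\}$. For $t\neq0$ we have $0<\arg f_+\le\theta$ and $\theta-\pi\le\arg f_-<0$. Since $S_\pm'=\frac12\int f_\pm^{-1/2}dt$, both derivatives are nonzero and
$$-\theta/2\le\arg S_+'<0<\arg S_-'\le(\pi-\theta)/2.\tag{15}$$
In particular $S_-'/S_+'$ is not real.

For $E\in\Pi_q$, the function $f_+$ takes no negative values in the half-strip $\operatorname{Re}t\ge0$, $-\pi/2\le\operatorname{Im}t\le0$, because $\operatorname{Im}\cosh2t\le0$ there. Cauchy's theorem for $\sqrt{f_+}$ on this half-strip gives
$$S_--S_+=i\pi\nu,\qquad\nu(E,q):=\frac1\pi\int_0^\pi\sqrt{E-2q\cos2x}\,dx,\qquad\operatorname{Re}\nu>0.\tag{16}$$

### Proof of Theorem 2

Call $(E,q)$ a *rescaled double point* if $(N^2E,N^2q)$ is a double point. In this proof $Q_\pm$ means $Q_\pm(N^2E,N^2q)$.

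**Step 1: the local lattice.** Put $T=(Q_-'/Q_-)/(Q_+'/Q_+)$. Where $Q_\pm$ and $Q_\pm'$ are nonzero, (12) shows that $F=\partial_EF=0$ is equivalent to
$$(T^{-1}-1)Q_+=i\varepsilon_1,\qquad(1-T)Q_-=i\varepsilon_0.\tag{17}$$
Asymptotic conditions of this form were found in [BCG] for an exactly solvable quartic problem.

Fix $P_0=(E_0,q_0)$ with $E_0\in\Pi_{q_0}\setminus\{\pm2q_0\}$. By (14) and (15), $T$ converges uniformly near $P_0$ to the non-real function $S_-'/S_+'$. With suitable branches of the logarithm,
$$G_N:=\frac1{\pi N}\Big(\log\big[-i(T^{-1}-1)Q_+\big],\ \log\big[-i(1-T)Q_-\big]\Big)\longrightarrow G:=\frac1\pi(S_+,S_-)$$
uniformly near $P_0$. By (17), the rescaled double points there are exactly the points of $G_N^{-1}(iN^{-1}\mathbb Z^2)$.

If $P_0$ violates the Boutroux conditions, some neighbourhood of $P_0$ therefore contains no rescaled double points for large $N$.

Suppose instead that $P_0$ satisfies them. Euler's identity for homogeneous functions gives
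$$\det\frac{\partial(S_+,S_-)}{\partial(E,q)}=\frac{S_-S_+'-S_+S_-'}{2q}.$$
At $P_0$ the numbers $S_\pm$ are purely imaginary, and by (16) they are not both zero. By (15) the determinant is nonzero. So $G$ and, for large $N$, $G_N$ are biholomorphic on a fixed neighbourhood of $P_0$, and $G_N^{-1}\to G^{-1}$.

It follows that, near $P_0$, $N^{-2}$ times the counting measure of rescaled double points converges to the image under $G^{-1}$ of Lebesgue measure on $i\mathbb R^2$.

By (15) and the real implicit function theorem, the surface $G^{-1}(i\mathbb R^2)$ is locally a smooth graph over the $q$-plane. Both $q$ and $(I_+,I_-)$ are coordinates on it. In the coordinate $q$, the limit measure thus has density $|\nabla I_+\times\nabla I_-|>0$.

**Step 2: no escape to infinity.** Let $q$ lie in a compact set, let $\operatorname{Im}E$ be bounded, and let $\operatorname{Re}E\to+\infty$. Then $|f_\pm|\asymp|E|+e^{2|t|}$. Splitting the integrals at $e^{2|t|}=|E|$ gives
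$$\mathcal V_\pm=O(|E|^{-1/2}),\qquad S_+=\sqrt E\log|E|+O(|E|^{1/2}),\qquad S_\pm'=O(|E|^{-1/2}\log|E|).$$
By (16), $|S_-'-S_+'|\asymp|E|^{-1/2}$. By (14) and Cauchy's estimate on unit discs,
$$Q_\pm'/Q_\pm=NS_\pm'+O(N^{-1}|E|^{-1/2}).$$
At a rescaled double point we would have
$$|Q_+|=\frac{|Q_-'/Q_-|}{|Q_+'/Q_+-Q_-'/Q_-|}=O(\log|E|).$$
This contradicts (14). So rescaled double points are bounded, uniformly in $N\ge1$, when $q$ lies in a compact set.

**Step 3: no escape to the corners.** Suppose rescaled double points $(E_N,q_N)$ tend to $(2q_0,q_0)$ as $N\to\infty$. By (13), $\operatorname{Re}S_-(2q_0-i\delta,q_0)<0$ for small $\delta>0$. By (14), $Q_-$ and $Q_-'$ are exponentially small near $(2q_0-i\delta,q_0)$.

By (11) and Lemma 1(1), their zeros lie above the strip (10). Their Hadamard products show that their moduli do not increase as $E$ moves vertically upward in the strip. So they are exponentially small at $(E_N,q_N)$ too.

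Then $F=0$ gives $|Q_+|\to1$, and $\partial_EF=0$ gives $Q_+'\to0$. But $(2q_0,q_0)\in U_+$ and $S_+'(2q_0,q_0)\neq0$, so (14) gives $|Q_+'/Q_+|\to\infty$. This is a contradiction. The corner $-2q_0$ is treated in the same way, with $Q_+$ and $Q_-$ exchanged.

**Step 4: existence and uniqueness of $E_*(q)$.** By (13), the corners $\pm2q$ do not satisfy the Boutroux conditions.

Suppose that $E_1\ne E_2$ in $\Pi_q$ both satisfy them. Let $M_\pm$ be the mean of $S_\pm'$ on the segment $[E_1,E_2]$. Both numbers $(E_2-E_1)M_\pm$ are purely imaginary, so $M_-/M_+$ is real. But the means also satisfy (15). This proves uniqueness.

Consider the set of $q$ in the upper half-plane for which a solution exists in $\Pi_q$.

- It is open. By Step 1 a solution extends to a local graph whose points are limits of rescaled double points. These lie in $\Pi_q$ by (10).
- It is closed. By (13) and the growth of $\operatorname{Re}S_+$, solutions cannot approach the corners or infinity.
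- It is nonempty, by Lemma 5 below with $k=k_*$.

So it is the whole upper half-plane.

Steps 1–3 and a partition of unity now give the counting formula. The density is homogeneous of degree $-1$ because $I_\pm$ are homogeneous of degree $\frac12$. ∎

## 7. The radii of convergence

For $0<k<1$ write $k'=\sqrt{1-k^2}$. Let $\mathbf K,\mathbf E$ have modulus $k$, and let $\mathbf K',\mathbf E'$ have modulus $k'$.

**Lemma 5.** *At $(E,q)=(k^2-k'^2,\ ikk')$ we have*
$$S_+=\overline{S_-}=(\mathbf K-2\mathbf E)+i(\mathbf K'-2\mathbf E').$$

*Proof.* The first equality holds because $f_-=\overline{f_+}$.

Put $z=e^{2t}$. Then $f_+=(k+ik'z)(k+ik'/z)$, and $S_+$ is the Hadamard finite part of $\int_0^\infty\sqrt{f_+}\,dz/(2z)$. The divergent terms are multiples of $z^{\pm1/2}$, and $\operatorname{Im}f_+>0$ for $\operatorname{Re}z>0$. So we may rotate the contour to $z=iu$, $u>0$.

On this ray $f_+=g/u$, where $g=(k-k'u)(ku+k')$. It is positive for $u<k/k'$ and negative for $u>k/k'$. Integration by parts gives
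$$\operatorname{Re}S_+=\int_0^{k/k'}u^{-1/2}\,d\sqrt g .$$
Substitute $u=(k/k')\cos^2\phi$ and write $\Delta=\sqrt{1-k^2\sin^2\phi}$. The integral becomes
$$\int_0^{\pi/2}(\Delta^{-1}-2\Delta)\,d\phi=\mathbf K-2\mathbf E .$$
For $u>k/k'$ we have $\sqrt{f_+}=i\sqrt{|f_+|}$. The substitution $u\mapsto1/u$ gives the same integral with $k$ and $k'$ exchanged. ∎

At $k=k_*$ the ratio $E/(2|q|)$ equals $0.8604\ldots$, which is the constant $\tilde C_0$ of [BM, §4.1.1].

### Proof of Theorem 3

Suppose $\rho_m\ge Rm^2$ along a subsequence, with $R>0$. By (1) it suffices to show $R\le R_*$.

The functions $e_m(q)=m^{-2}\lambda_m(m^2q)$ are holomorphic in $|q|<R$. By analytic continuation of the identity $D=0$, they are rescaled eigenvalues throughout this disc. So $|\operatorname{Im}e_m|\le2R$, and $e_m(0)=1$. By Montel's theorem, a subsequence converges locally uniformly to a holomorphic function $e$.

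For small real $q$ we have $|e_m(q)-1|\le2|q|$, and the eigenfunction has $m$ zeros in $[0,\pi)$. The Liouville–Green approximation on the real line counts these zeros as $m\,\nu(e_m(q),q)+O(1)$. Hence
$$\nu(e(q),q)=1\qquad\text{near }q=0.\tag{18}$$
Near $(1,0)$, the function $\nu$ is real for real arguments and even in $q$, and $\partial_E\nu\ne0$. So $e$ is even with real Taylor coefficients. In particular $e(is)$ is real for $0<s<R$.

Let $s_1\le R$ be maximal such that $e(is)>0$ on $[0,s_1)$. By analyticity, (18) holds at $q=is$ for $0<s<s_1$. For such $s$ write
$$(e(is),is)=r^2\,(k^2-k'^2,\ ikk'),\qquad r>0,\quad 2^{-1/2}<k<1 .$$

By (12), $|Q_+|+|Q_-|\ge1$ at every eigenvalue. By (14) and Lemma 5, this forces $\mathbf K-2\mathbf E\ge0$. Since $\mathbf K-2\mathbf E$ increases with $k$, we get $k\ge k_*$. Therefore
$$e(is)=s\Big(\frac k{k'}-\frac{k'}k\Big)\ge s\Big(\frac{k_*}{k_*'}-\frac{k_*'}{k_*}\Big).$$
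The constant on the right is positive, so continuity gives $s_1=R$.

By (16), (18) and Lemma 5, $1=\frac2\pi\,r\,(2\mathbf E'-\mathbf K')$. Hence
$$s=r^2kk'=\frac{\pi^2kk'}{4(2\mathbf E'-\mathbf K')^2}.$$
At $k=k_*$, Legendre's relation $\mathbf E\mathbf K'+\mathbf E'\mathbf K-\mathbf K\mathbf K'=\pi/2$ gives $2\mathbf E'-\mathbf K'=\pi/\mathbf K$. So the right side equals $R_*$ there. For $k\ge k_*$, the product $kk'$ decreases and $2\mathbf E'-\mathbf K'$ increases.

Thus $s\le R_*$ for every $s<R$, and so $R\le R_*$. ∎
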